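\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\CB}{\mathcal{B}}
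\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}

\title{Zilber--Pink in $Y(1)^n$: curves meeting a special curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Zilber--Pink conjecture for every curve in $Y(1)^n$, defined over $\Qb$, whose closure in $X(1)^n$ meets a special curve, either in the interior or in the boundary. In particular it holds for curves through a CM point. For plane curves whose closure contains a special point we obtain large Galois orbits from a single modular relation.
\end{abstract}

\section{Introduction}

This paper gives lower bounds for the Galois orbits of points with isogenous coordinates on curves in $Y(1)^n$, and deduces new cases of the Zilber--Pink conjecture.

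Curves in $Y(1)^n$ will always be irreducible and defined over $\Qb$. We write $\bar C$ for the closure of a curve $C$ in $X(1)^n=(\mathbb P^1)^n$, and call $C$ \emph{Hodge generic} if it lies in no proper special subvariety. The Zilber--Pink conjecture asserts that only finitely many points of such a curve lie on special subvarieties of codimension at least two. Habegger and Pila \cite{HP12} reduced it to a lower bound for the Galois orbits of the points that satisfy two modular relations
\[
\Phi_M(x_a,x_b)=\Phi_N(x_{a'},x_{b'})=0 .
\]
This has led to the following results.

\begin{theorem}\label{known}
The Zilber--Pink conjecture holds for a Hodge generic curve $C\subset Y(1)^n$ in each of these cases:
\begin{enumerate}
\item $C$ is asymmetric \cite[Theorem 1]{HP12};
\item $\bar C$ contains $(\infty,\dots,\infty)$ \cite{DO25};
\item up to the order of the coordinates, $\bar C$ contains $(\infty,\dots,\infty,\zeta)$ with $\zeta$ a singular modulus \cite[Theorem 1.4]{Pap24};
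\item $n=3$ \cite[Theorem 1.1]{Pap26}.
\end{enumerate}
\end{theorem}

The last three cases rest on Andr\'e's G-functions method \cite{And89}. The final section of \cite{Pap24} deals more generally with relations among those coordinates that are infinite or CM at a given boundary point. Case 4 was preceded by the work of Daw, Orr and Papas \cite{DOP25} on curves in $Y(1)^3$ that meet a modular curve in the boundary. It disposes of two relations with a common coordinate. For two disjoint pairs of coordinates, that is, for curves in $Y(1)^4$, these papers need asymmetry or a special kind of degeneration, and this is the case recorded as open in \cite[\S1.1]{ADEF}.

Our condition requires no degeneration.

\begin{definition}
A point of $X(1)$ is \textbf{special} if it is $\infty$ or a singular modulus. Two points $x,y\in Y(1)$ are \textbf{isogenous}, written $x\sim y$, if $\Phi_N(x,y)=0$ for some $N$. A point of $X(1)^n$ \textbf{lies on a special curve} if its non-special coordinates, if it has any, are pairwise isogenous.
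\end{definition}

\begin{theorem}\label{zpmain}
Let $C\subset Y(1)^n$ be a Hodge generic curve. Assume that some point of $\bar C(\Qb)$ lies on a special curve.

Then $C$ satisfies the Zilber--Pink conjecture.
\end{theorem}

This contains cases 2 and 3 of Theorem \ref{known}. It also contains case 4, because for $n=3$ there is nothing to prove when the hypothesis fails. Compared with case 3, the point may lie in the interior, any number of its coordinates may be CM, and one coordinate, or one isogeny class of coordinates, may be arbitrary. For instance the theorem applies to every Hodge generic curve that meets a coordinate axis.

The proof also gives large Galois orbits for intersections of the expected dimension, about which the Zilber--Pink conjecture says nothing.

\begin{theorem}\label{onerelation}
Let $C\subset Y(1)^2$ be a Hodge generic curve such that $\bar C$ contains a point with two special coordinates. There are $\kappa_1,\dots,\kappa_4>0$ such that, for every $N$, every non-CM point $s\in C$ with $\Phi_N(s_1,s_2)=0$ satisfies
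\[
h(s)\le \kappa_1[\Q(s):\Q]^{\kappa_2}\qquad\text{and}\qquad [\Q(s):\Q]\ge \kappa_3N^{\kappa_4}.
\]
\end{theorem}

As an example, take
\[
C=\{(x,y,2x,2y):\ x^2y^2+x^2+y^2+x+y=0\}\subset Y(1)^4 .
\]
Its boundary points are $(\infty,\pm i,\infty,\pm2i)$ and $(\pm i,\infty,\pm 2i,\infty)$. Their finite coordinates are not singular moduli, since they have no real conjugate. The curve is Hodge generic, because functions satisfying a modular relation have the same poles and the line of slope $2$ is not modular. All four coordinates have degree $2$, so Theorem \ref{known} does not apply. Theorem \ref{zpmain} does, as $C$ contains the origin.

We do not prove the conjecture for all curves. Remark \ref{limit} explains where the argument stops. The paper \cite{ADEF} also refers to a preprint of OpenAI, dated 11 December 2026 and entitled \emph{Effective Zilber--Pink for mixed Shimura varieties}. We have not seen that text, so we cannot compare its results with ours, and nothing below depends on it.

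Our most general finiteness statement is Theorem \ref{zpgen}.

\subsection{Summary}

We use algebraic functions in place of G-functions. An isogeny at a point $s$ lifts $s$, over a field independent of $m$, to a cover of the curve that parametrizes isomorphisms of $m$-torsion. In Section \ref{sec:background} we show that the proximity of $s$ to a fixed point $c$ is shared evenly among the points of such a cover above $c$. This is a form, with polynomial error, of the decomposition theorem of Sprind\v zuk and Bombieri \cite{Bom83}. We also prove a version in two variables and the monodromy statements we need.

In Section \ref{sec:relations} we attach a trace modulo $m$ to each point above $c$. We show that two conjugates of $s$ can seldom be close to $c$ with related traces, unless they lie on one of finitely many correspondences. Section \ref{sec:heights} contains the height bound and its applications.

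Several ideas come from OpenAI's work on curves in $\mathcal A_2$ \cite{OAIa,OAIb}, adapted to $Y(1)^3$ in \cite{Pap26}. These are the comparison of a point with its Frobenius conjugate, the descent to a subvariety when an auxiliary function vanishes, the finite list of correspondences, and the use of a degenerate position at an auxiliary level to exclude them. The comparison of two endomorphisms of a reduction appears earlier in \cite{DOP25}. What we add is the treatment of disjoint pairs, of a single isogeny at a CM point, including the correspondences that exchange the two coordinates, and of a single isogeny at the boundary. For the last we bound the number of places that matter independently of the degree, and then argue as in Runge's method, whose use on modular curves we know from Bilu and Parent \cite{BP11}.

\subsection{Notation}

We put $G_L=\Gal(\Qb/L)$. Let $\CM$ be the set of absolute values on $\Qb$ extending a standard absolute value of $\Q$. We call its elements places. It carries the measure for which the places above a place $w$ of a number field $L$ have mass $[L_w:\Q_w]/[L:\Q]$. The group $G_\Q$ acts by $|\sigma a|_{\sigma v}=|a|_v$ and preserves this measure. We put $\epsilon(v)=1$ for archimedean $v$, and $\epsilon(v)=0$ otherwise.

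The Weil height is $h(a)=\int\log^+|a|_v\,dv$. By the product formula,
\begin{equation}\label{liouville}
-\int_U\log|a|_v\,dv\le h(a)\qquad(a\ne0,\ U\subset\CM).
\end{equation}
The height of a point of $Y(1)^n$ is the largest height of a coordinate. The height of a polynomial is the projective height of its coefficients. Standard properties of heights are in \cite[Part B]{HS}.

\section{Algebraic functions and proximity}\label{sec:background}

\subsection{Families of elliptic curves}\label{sec:setting}

We use the following two theorems.

\begin{theorem}[Masser--W\"ustholz; {\cite[Th\'eor\`eme 1.4]{GR14}}]\label{isogthm}
If $A$ and $A'$ are abelian varieties of dimension $g$ which are isogenous over a number field $L$, there is an isogeny $A'\to A$ of degree at most $\max\{2,[L:\Q],h_F(A)\}^{\kappa(g)}$. Here $h_F$ is the stable Faltings height.
\end{theorem}

For an elliptic curve, each of $\max\{1,h_F\}$ and $\max\{1,h(j)\}$ is at most a constant multiple of the other. Homomorphisms between elliptic curves over $L$ are defined over an extension of bounded degree. So the theorem bounds the least degree of an isogeny between two elliptic curves by a polynomial in the degree of $L$ and the height of either $j$-invariant.

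\begin{theorem}[Deligne, Andr\'e; {\cite[\S5]{And92}}]\label{dense}
Let $C\subset Y(1)^r$ be a Hodge generic curve with no constant coordinate, and $\CZ$ an irreducible analytic component of its preimage in $\HH^r$. The stabilizer of $\CZ$ in $\SL_2(\Z)^r$ is Zariski dense in $\SL_2^r$. In particular $\CZ$ is Zariski dense in $\C^r$.
\end{theorem}

Our main technical result is the next statement. It is proved in Section \ref{sec:proofheight}.

\begin{theorem}\label{heightbound}
Let $C\subset Y(1)^r$ be a Hodge generic curve with no constant coordinate, let $c\in\bar C(\Qb)$, and let $\CP$ be a set of pairs of indices. Assume one of the following.
\begin{enumerate}
\item[(I)] $r=2$, $\CP=\{(1,2)\}$, and $c_1,c_2$ are special.
\item[(II)] $r=3$, $\CP=\{(1,2),(1,3)\}$, and $c_1\sim c_2\sim c_3$ are not special.
\item[(III)] $r=4$, $\CP=\{(1,2),(3,4)\}$, $c_1\sim c_3$ are not special, and each of $c_2,c_4$ is special or isogenous to $c_1$.
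\end{enumerate}
Call two indices \emph{linked} if they lie in the same component of the graph with edges $\CP$. Then there are $\kappa_1,\kappa_2$ such that
\[
h(s)\le\kappa_1[\Q(s):\Q]^{\kappa_2}
\]
for every $s\in C(\Qb)$ without special coordinates for which $s_a\sim s_b$ exactly when $a$ and $b$ are linked.
\end{theorem}

Case (II) is \cite[Theorem 1.2]{Pap26}. We include it because it needs almost no extra work.

\subsubsection{Reductions}\label{sec:reductions}

Following \cite{Pap24}, we call the index $i$ \emph{singular} if $c_i=\infty$, \emph{smooth} otherwise, and \emph{CM} if $c_i$ is a singular modulus. It is \emph{special} if it is singular or CM.

Let $S$ be the smooth projective curve obtained by adjoining to $\Qb(C)$ a Legendre parameter $\lambda_i$ for each coordinate. Lift $c$ to $S$, and choose $\lambda_i$ with $\lambda_i(c)=0$ when $i$ is singular. Let
\[
E_i:\ Y^2=X(X-1)(X-\lambda_i).
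\]
Fix a function $t$ on $S$ with a simple zero at $c$. For each CM index fix a nonzero $\theta_i\in\End(E_{i,c})$ of trace zero. For each non-special index fix an isogeny $\psi_i:E_{i,c}\to E_{1,c}$, with $\psi_1=1$. Let $K$ be a number field over which all these data are defined.

Lift a point $s$ as in the theorem to $S$. For $e=(a,b)\in\CP$ let $\phi_e$ be a generator of $\Hom(E_{a,s},E_{b,s})\simeq\Z$, and let $N_e$ be its degree. The field $k$ generated over $K(s)$ by the $\phi_e$ has degree at most $4$ over $K(s)$. Put
\[
d=[k:\Q],\qquad H=h(t(s)).
\]
Since $h(s)\ll 1+H$, it is enough to bound $H$ by a polynomial in $d$.

\emph{Until the end of Section \ref{sec:proofheight} we suppose that Theorem \ref{heightbound} fails.} There is then a sequence of points $s$ whose $\nu$-th term has $H>(2d)^\nu$. With $Q=2d\log H$ we have
\[
H/Q^A\longrightarrow\infty\qquad\text{for every }A .
\]
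All objects below may depend on $\nu$, and assertions are made for large $\nu$. A quantity is \textbf{controlled} if it is $O(Q^A)$ for some $A$. It is \textbf{negligible} if it is $O(H/Q^A)$ for every $A$. Controlled quantities are negligible, and $\log N_e$ is controlled by Theorem \ref{isogthm}. An \textbf{error term} is a non-negative function on $\CM$ with controlled integral.

We use two conventions. When an argument applies to each of a controlled number of quantities, we bound their sum by applying it to the largest one. When an argument has two alternatives, we treat the two subsequences separately.

\subsection{Controlled curves}\label{sec:controlled}

\begin{definition}
Let $X$ be a smooth projective irreducible curve over $\Qb$ with a non-constant function $t$ of controlled degree $D$. A function $u\in\Qb(X)$ is \textbf{controlled} if, for some controlled $B$,
\[
h(u(x))\le B\,\bigl(1+h(t(x))\bigr)
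\]
for all but finitely many $x\in X(\Qb)$. The curve $X$ is \textbf{controlled} if $\Qb(X)$ is generated over $\Qb(t)$ by a controlled number of controlled functions. A point $P\in X(\Qb)$ is \textbf{large} if $h(t(P))=H$.
\end{definition}

Sums and products of a controlled number of controlled functions are controlled, and so are inverses. The curve $S$ is controlled and $s$ is a large point. For a zero $x$ of $t$ we put $e_x=\ord_xt$, and we expand functions at $x$ in a parameter $\tau$ with $\tau^{e_x}=t$.

\begin{lemma}\label{eisenstein}
Let $u\neq0$ be a controlled function on $X$.
\begin{enumerate}
\item The degree of $u$ is controlled, and $F(t,u)=0$ for an irreducible polynomial $F$ of controlled degree and height. A large point is neither a zero nor a pole of $u$.
\item There is an error term $\alpha$ such that, at every zero of $t$, the expansion $u=\sum_{j\ge j_0}a_j\tau^j$ with $a_{j_0}\ne 0$ satisfies $\log|a_j|_v\le(j-j_0+1)\alpha(v)$ for all $j$ and $v$. If $F$ is defined over $K$, we may take $\alpha$ invariant under $G_K$.
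\end{enumerate}
\end{lemma}

\begin{proof}
The ratio $h(u(x))/h(t(x))$ tends to $\deg u/D$ as $h(t(x))\to\infty$. So $\deg u\le BD$, and $\deg F$ is controlled. By B\'ezout's theorem, $F$ is determined up to a scalar by its degree and by $(\deg F)^2+1$ of its zeros. Choose these zeros with $t$ a root of unity. They have controlled height, and Cramer's rule bounds the height of $F$. If $u(P)=0$, then $t(P)$ is a root of the nonzero polynomial $F(t,0)$, so $P$ is not large. The same applies to $1/u$.

Part 2 is the quantitative Eisenstein theorem \cite{DvdP,BB13}. It provides such a function $\alpha$, depending only on the restriction of $v$ to the field of coefficients of $F$, whose integral is bounded by an absolute polynomial in the degree and height of $F$.
\end{proof}

Let $X$ be controlled and $P$ a large point. Some linear combination of the generators, with integer coefficients in $[0,D^2]$, generates $\Qb(X)$ over $\Qb(t)$. Multiplying it by the leading coefficient of its equation, we get a controlled generator $f$ whose equation $F(t,f)=0$ is monic in $f$. Let $f_x(\tau)$ be its expansion at $x$, and $\alpha$ its error term from Lemma \ref{eisenstein}. Put
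\[
\delta_P(v)=\log^+|t(P)|_v^{-1},\qquad W(U)=\int_U\delta_P(v)\,dv .
\]
We call $W(U)$ the \textbf{weight} of $U\subset\CM$. The total weight is $H$. A property holds for \textbf{almost all} $v$ if it holds outside a set of controlled weight. For any error term $\alpha'$ we have $\delta_P(v)>\alpha'(v)$ for almost all $v$.

Suppose that $\delta_P(v)>D(\alpha(v)+\epsilon(v))$. Each series $f_x$ then converges $v$-adically at the $e_x$-th roots of $t(P)$. The $D$ values obtained are the roots of $F(t(P),\cdot)$. They are distinct, since the discriminant of $F$ is a nonzero controlled function. Hence there is a unique pair $(x,\xi)$ with
\[
\xi^{e_x}=t(P),\qquad f(P)=f_x(\xi).
\]
We write $x=x_P(v)$ and call it the point \textbf{attached} to $P$ at $v$. It is defined for almost all $v$. If $X,t,f$ are defined over $K$ and $P$ over $k$, then
\begin{equation}\label{equivariance}
x_P(\rho v)=\rho\,x_P(v)\qquad(\rho\in G_k).
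\end{equation}
On a conjugate curve we use the conjugate choices, so that $x_{\sigma P}(\sigma v)=\sigma x_P(v)$ for $\sigma\in G_\Q$.

\begin{lemma}\label{local}
For each controlled $u\ne0$ there is an error term $\alpha'$ such that, for almost all $v$ and with $x=x_P(v)$,
\[
\Bigl|\,\log|u(P)|_v+\frac{\ord_xu}{e_x}\,\delta_P(v)\Bigr|\le\alpha'(v).
\]
In particular, for almost all $v$, if $u$ vanishes at $x_P(v)$ then $|u(P)|_v<1$.
\end{lemma}

\begin{proof}
Let $q(t)$ be the product of the discriminant of $F$ and the leading coefficient of the equation of $u$. Then $qu\in\Qb[t,f]$ and $q(t(P))\ne0$. So $u(P)=\sum a_j\xi^j$ whenever this series converges. By Lemma \ref{eisenstein} the leading coefficient $a_{j_0}$ has controlled height, so $\bigl|\log|a_{j_0}|_v\bigr|$ is an error term. The same lemma shows that, once $\delta_P(v)$ exceeds a suitable error term, the series converges and its first term is more than $2^{\epsilon(v)}$ times as large as the sum of the others.
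\end{proof}

\subsection{The distribution of proximity}

For a set $\Sigma$ of zeros of $t$ on $X$, put $\mu(\Sigma)=D^{-1}\sum_{x\in\Sigma}e_x$.

\begin{prop}\label{equi}
The difference $W(\{v:x_P(v)\in\Sigma\})-\mu(\Sigma)H$ is negligible.
\end{prop}

\begin{proof}
We may assume that $\mu=\mu(\Sigma)>0$. Let $L\ge2$ be a controlled integer and $T=\lfloor L/\mu\rfloor$. We look for a nonzero function
\begin{equation}\label{aux}
u=\sum_{0\le i\le L,\ 0\le j<D}c_{ij}\,t^if^j\qquad\text{with}\qquad\ord_xu\ge e_xT\quad(x\in\Sigma).
\end{equation}
These are $\mu DT\le LD$ linear conditions on $(L+1)D$ unknowns. Their coefficients have controlled height by Lemma \ref{eisenstein}. By Cramer's rule there is a solution of controlled height, and then $u$ is controlled.

Let $B$ be the constant in the height inequality for $f$. Then $h(u(P))$ is at most $(L+DB)H$ plus a controlled quantity. Since $u(P)\ne0$, Lemma \ref{local} and \eqref{liouville} give
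\[
W(\{v:x_P(v)\in\Sigma\})\le\mu\,\frac{L+DB}{L-1}\,H+(\text{controlled}).
\]
We may take $L\ge Q^A(DB+1)$ for any $A$. This proves the upper bound. The lower bound follows from the upper bound for the complement of $\Sigma$, since the total weight is $H$.
\end{proof}

For large points $P,P'$ on two controlled curves, the \textbf{joint weight} of a set $U$ is $\int_U\min\{\delta_P,\delta_{P'}\}\,dv$.

\begin{lemma}\label{functorial}
Let $\varphi:Y\to X$ be a non-constant morphism of controlled curves such that the function $t$ of $X$ is controlled on $Y$. Let $P^*\in Y$ and $P=\varphi(P^*)$ be large. Then $\varphi(x_{P^*}(v))=x_P(v)$ outside a set of controlled joint weight.
\end{lemma}

\begin{proof}
A controlled function $u\ne0$ on $X$ is also controlled on $Y$. Suppose that it vanishes at $x_P(v)$ but not at $\varphi(x_{P^*}(v))$. Comparing the estimates of Lemma \ref{local} on $X$ and on $Y$ bounds $\delta_P(v)$ by an error term. So this happens only on a set of controlled joint weight.

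Taking $u=t$, we may assume that $\varphi(x_{P^*}(v))$ is a zero of $t$. It remains to find, for distinct zeros $x,x'$ of $t$, a controlled function vanishing at $x$ but not at $x'$. Take $u$ as in \eqref{aux} with $\Sigma=\{x\}$. Then $\deg u\le LD+D\deg f$ and $\ord_xu\ge LD-D$. Hence $\ord_{x'}u\le D_1:=D+D\deg f$. For $L>D_1$ the function $u/t^{D_1}$ has the required property.
\end{proof}

\begin{prop}\label{twovar}
Let $X,X'$ be controlled curves with large points $P,P'$, and let $R$ be a controlled positive integer. Let $\Sigma$ be a set of pairs $(x,x')$ of zeros of $t$ and $t'$ with $\sum_\Sigma e_xe_{x'}\le DD'/R^2$. Then one of the following holds.
\begin{enumerate}
\item The set of $v$ with $(x_P(v),x_{P'}(v))\in\Sigma$ has joint weight at most $4H/R$.
\item The point $(t(P),t'(P'))$ lies on an irreducible plane curve whose equation has controlled degree and height.
\end{enumerate}
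\end{prop}

\begin{proof}
Let $B,B'$ be the constants for $f,f'$. Let $L\ge DB+D'B'$ be a controlled positive integer, and $T=RL$. The $(L+1)^2DD'$ functions
\[
t^i\,t'^{\,i'}f^j f'^{\,j'}\qquad(0\le i,i'\le L,\quad 0\le j<D,\quad 0\le j'<D')
\]
are linearly independent on $X\times X'$. We ask for a linear combination $u$ whose expansion at each $(x,x')\in\Sigma$ lies in the ideal $(t^T,t'^{\,T})$ of $\Qb[[\tau,\tau']]$. These are $T^2\sum_\Sigma e_xe_{x'}\le L^2DD'$ conditions. As before, there is a nonzero solution of controlled height.

On the $v$-adic polydisc on which we evaluated $f_x$ and $f'_{x'}$, the function $\log|u|_v$ is at most an error term. The logarithms of its radii are the negatives of error terms. So Cauchy's inequalities give an error term $\alpha''$ with
\[
\log|u(P,P')|_v\le-T\min\{\delta_P(v),\delta_{P'}(v)\}+\alpha''(v)
\]
for the places in part 1, apart from a set of controlled joint weight. Moreover $h(u(P,P'))$ is at most $3LH$ plus a controlled quantity. If $u(P,P')\ne0$, part 1 follows from \eqref{liouville}.

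If $u(P,P')=0$, the norm of $u$ to $\Qb(t,t')$ is a nonzero polynomial vanishing at $(t(P),t'(P'))$. It is obtained by taking resultants with the equations of $f$ and $f'$, so its degree and height are controlled. By Gelfond's inequality the same holds for its irreducible factors.
\end{proof}

\subsection{Monodromy}

The argument with the graph in the next proof is due to Masser and W\"ustholz \cite{MW93}.

\begin{lemma}\label{monodromy}
Let $Z$ be a controlled curve, and let $\CE_1,\dots,\CE_q$ be a bounded number of Legendre curves whose parameters are non-constant controlled functions on $Z$. Assume that $Z$, $t$ and these parameters are defined over a number field $L$ of controlled degree. Assume that $\CE_1$ is not isogenous to any other $\CE_i$ over the algebraic closure of $\Qb(Z)$.

Then, for all primes $\ell$ beyond a controlled bound, the geometric monodromy group in $\prod_i\SL(\CE_i[\ell])$ contains $\SL(\CE_1[\ell])\times1\times\dots\times1$.
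\end{lemma}

\begin{proof}
The Legendre family has monodromy $\SL_2(\F_\ell)$ for odd $\ell$. So each projection of our group has index at most the degree of the corresponding parameter, which we may assume to be less than $\ell$. A subgroup of index less than $\ell$ contains every element of order $\ell$. Hence each projection is surjective.

It is enough to prove surjectivity onto each pair of factors $(1,i)$. For then the kernel of the $i$-th projection maps onto the perfect group $\SL(\CE_1[\ell])$, and so does an iterated commutator of these kernels.

We first find a point $z\in Z(\Qb)$ of controlled degree at which $\CE_{1,z}$ and $\CE_{i,z}$ are non-isogenous elliptic curves of controlled height. For each integer $1\le a\le R$ choose $z$ with $t(z)=a$, and discard the controlled number of points with a singular fiber. For some controlled $B\ge2$, the others have degree at most $B$ and fibers of height at most $B\log R$. If the two fibers are isogenous, Theorem \ref{isogthm} shows that $z$ is a zero of $\Phi_N(j(\CE_1),j(\CE_i))$ for some $N\le(B\log R)^{O(1)}$. These functions are nonzero. After enlarging $B$ they have $(B\log R)^{O(1)}$ zeros in all. So a suitable controlled $R$ provides the point $z$.

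Suppose that the projection to the pair is not surjective. By Goursat's lemma its image in $\PSL_2(\F_\ell)^2$ is the graph of an automorphism. Every automorphism comes from $\PGL_2(\F_\ell)$. So this one is induced by a linear isomorphism $\omega:\CE_1[\ell]\to\CE_i[\ell]$, unique up to a scalar. The absolute Galois group of $L(Z)$ normalizes the geometric monodromy, so it acts on $\omega$ by scalars. These are $\pm1$ by the Weil pairing. Thus $\CE_{1,z}[\ell]\simeq\CE_{i,z}[\ell]$ over an extension of $L(z)$ of degree at most two.

Let $A=\CE_{1,z}\times\CE_{i,z}$, and let $A'$ be its quotient by the graph of this isomorphism. By Theorem \ref{isogthm} there is an isogeny $A'\to A$ whose degree $b$ has a controlled bound independent of $\ell$. The composite $A\to A'\to A$ has degree $\ell^2b$. It is diagonal, since the factors are not isogenous. It kills the graph, and therefore all of $A[\ell]$. Hence $\ell^2\le b$.
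\end{proof}

\subsection{Exceptional curves}\label{sec:exceptional}

For $\sigma\in G_\Q$ we denote by $S',c',E'_i,s',\dots$ the conjugates under $\sigma$ of $S,c,E_i,s,\dots$. The data defined over $K$ have finitely many conjugates.

\begin{definition}
An irreducible curve $\Gamma\subset S\times S'$ dominating both factors is \textbf{exceptional} if there is a permutation $\pi$ of the indices such that $E'_i$ is isogenous to $E_{\pi(i)}$, for all $i$, over the algebraic closure of $\Qb(\Gamma)$. A point of $S\times S'$ is exceptional if it lies on such a curve.
\end{definition}

\begin{lemma}\label{finiteexc}
There are only finitely many exceptional curves.
\end{lemma}

\begin{proof}
Fix $\pi$. Let $\CZ$ and $\CZ'$ be analytic components of the preimages in $\HH^2$ of the plane curves parametrized by $(j(E_{\pi(1)}),j(E_{\pi(2)}))$ and $(j(E'_1),j(E'_2))$. Let $\Gamma$ be exceptional, with cyclic isogenies of degrees $n_1,n_2$ for $i=1,2$. Lifting a germ of $\Gamma$ gives primitive integer matrices $g_i$ of determinant $n_i$ with $(g_1,g_2)\CZ=\CZ'$. All such pairs lie in one coset of the stabilizer $\Lambda$ of $\CZ$ in $\PSL_2(\R)^2$.

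The group $\Lambda$ is closed. By Theorem \ref{dense} its subgroup $\Lambda_0=\Lambda\cap\PSL_2(\Z)^2$ is Zariski dense, so the Lie algebra of $\Lambda$ is an ideal. It contains neither factor, since both coordinates vary on the curve $\CZ$. So $\Lambda$ is discrete. It acts on $\CZ$ faithfully and properly discontinuously, and it preserves the hyperbolic area. Hence some open subset of $\CZ$ has pairwise disjoint translates under $\Lambda$. The area of $\Lambda_0\backslash\CZ$ is that of an algebraic curve in $Y(1)^2$, which is finite. It follows that $[\Lambda:\Lambda_0]<\infty$.

Thus $n_1$ takes finitely many values, and $\Gamma$ is a component of one of the finitely many curves $\Phi_{n_1}(j(E_{\pi(1)}),j(E'_1))=0$.
\end{proof}

For each exceptional $\Gamma$ we fix a smooth projective cover $\hat\Gamma$ over which isogenies $\Psi_i:E'_i\to E_{\pi(i)}$ are defined. They extend over the points where the fibers are smooth.

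Now spread out the finitely many curves $S$, $S'$, $\hat\Gamma$, with their morphisms, marked points and isogenies, to smooth projective models over a ring of $S$-integers. We obtain a finite set $\CB\ni2,\infty$ of places of $\Q$, containing the prime divisors of all $\deg\Psi_i$, with the following properties at each $v$ not above $\CB$.
\begin{enumerate}
\item[(B1)] There is a finite set of functions on $S$, independent of $v$ and vanishing at $c$, such that a point at which they all have absolute value less than $1$ has the same reduction as $c$. At such a point $E_i$ has multiplicative reduction if $i$ is singular. If $i$ is smooth it has the same good reduction $\bar E_i$ as $E_{i,c}$.
\item[(B2)] Suppose that all indices are smooth. If $z\in\hat\Gamma(\Qb)$ lies above a point with the same reduction as $(c,c')$, there is $z_0\in\hat\Gamma(\Qb)$ above $(c,c')$ such that $\Psi_{i,z}$ and $\Psi_{i,z_0}$ have the same reduction for all $i$.
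\end{enumerate}
For (B2), note that the preimage of the section $(c,c')$ in the model of $\hat\Gamma$ has no vertical components once finitely many primes are removed.

\section{Isogenies and relations at finite level}\label{sec:relations}

\subsection{Isogenies and covers}

Call a prime $\ell$ \textbf{admissible} if it is controlled and satisfies these conditions:
\begin{itemize}
\item it exceeds a large absolute constant, and the bounds of Lemma \ref{monodromy} for the curves $E_i$ over $S$;
\item it divides none of the integers $N_e$, $\deg\psi_i$, $\deg\theta_i$, $\deg\Psi_i$, nor $\ord_c\lambda_i$ for singular $i$;
\item it splits in $\Q(\theta_i)$ for each CM index $i$.
\end{itemize}
The split primes have positive density and $\log N_e$ is controlled. So there are admissible primes beyond any controlled bound. An \textbf{admissible level} is a product of a bounded number of distinct admissible primes.

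Let $m$ be an admissible level. Over the locus in $S$ where the $E_i$ are smooth, consider the finite \'etale cover parametrizing tuples $y=(y_e)_{e\in\CP}$, where for $e=(a,b)$
\[
y_e:E_a[m]\longrightarrow E_b[m]
\]
is an isomorphism raising the Weil pairing to the power $N_e$. Let $X_m\to S$ be its smooth compactification. It is defined over $K$. By Lemma \ref{monodromy} the geometric monodromy over $S$ is all of $\prod_i\SL(E_i[\ell])$ for each $\ell\mid m$. For distinct primes these groups have no common nontrivial quotient, so the same holds modulo $m$. Hence $X_m$ is geometrically irreducible.

The curve $X_m$, with the function $t$, is controlled. Indeed, its function field is generated over that of $S$ by the coefficients of the polynomials
\[
\prod_{0\ne T\in E_a[m]}\bigl(U_0+U_1X(T)+U_2Y(T)+U_3X(y_eT)+U_4Y(y_eT)\bigr),
\]
and the coordinates of a torsion point on a Legendre curve with parameter $\lambda$ have height $O(1+h(\lambda))$. These generators are defined over $K$, so we may choose $f$ over $K$.

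The isogenies $\phi_e$ give a large point $P_m\in X_m(k)$ above $s$. We write $x_m(v)$ for the point attached to it, and put
\[
\CU=\{v\in\CM:\ x_s(v)=c\}.
\]
The set $\CU$ is stable under $G_k$, and $x_m$ is equivariant, by \eqref{equivariance}. By Lemma \ref{functorial}, for almost all $v$ the point $x_m(v)$ lies above $c$ if and only if $v\in\CU$.

\subsection{A trace}\label{sec:trace}

Let $\CK$ be the field of Puiseux series in $t$ over $\Qb$, and embed $\Qb(S)$ in it by expansion at $c$. Put $V_i=E_i(\CK)[m]$. Let $\CY_m$ be the set of tuples $y=(y_e:V_a\to V_b)$ as above, so that $\CY_m=\prod_{\ell\mid m}\CY_\ell$. Fix a topological generator $\gamma$ of the inertia group $\Gal(\CK/\Qb((t)))$. The points $x\in X_m$ above $c$ are the orbits of $\gamma$ on $\CY_m$, and $e_x$ is the size of the orbit.

If $i$ is smooth, then $V_i=E_{i,c}[m]$ and $\gamma$ acts trivially on it. So $\psi_i$ and $\theta_i$ act on these modules. For a CM index, $\theta_i$ has two opposite nonzero eigenvalues in $\F_\ell$, for each $\ell\mid m$. If $i$ is singular, we \emph{define} $\theta_i=\gamma-1\in\End(V_i)$. By the theory of the Tate curve, $\theta_i^2=0$ and $\theta_i\ne0$ modulo each $\ell\mid m$.

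To $y\in\CY_m$ we attach two endomorphisms $\beta_1,\beta_2$ of $V_1$. In case (I) we put
\[
\beta_1=\theta_1,\qquad\beta_2=y_{(1,2)}^{-1}\,\theta_2\,y_{(1,2)} .
\]
In cases (II) and (III), if $e=(a,b)$ is the $j$-th pair in $\CP$, we put
\[
\beta_j=\begin{cases}
\psi_b\,y_e\,\psi_a^{-1}&\text{if $b$ is not special},\\[2pt]
\psi_a\,y_e^{-1}\theta_b\,y_e\,\psi_a^{-1}&\text{if $b$ is special}.
\end{cases}
\]
In all cases let
\[
J(y)=\tr(\beta_1\beta_2)\in\Z/m\Z .
\]
Since $\gamma$ commutes with the $\psi_i$ and $\theta_i$, this is a function of the point $x\in X_m$ above $c$ defined by $y$.

An element $\rho\in G_K$ acts on the coefficients of Puiseux series. It commutes with $\psi_i$ and $\theta_i$ for smooth $i$. If $\chi$ is the cyclotomic character then $\rho\gamma\rho^{-1}=\gamma^{\chi(\rho)}$, so $\rho\theta_i\rho^{-1}=\chi(\rho)\theta_i$ for singular $i$. Writing $n_\infty$ for the number of singular indices, we get
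\begin{equation}\label{galoisJ}
J(\rho x)=\chi(\rho)^{-n_\infty}J(x)\qquad(\rho\in G_K).
\end{equation}

\begin{lemma}\label{spread}
Let $\ell$ be an admissible prime. The proportion of $y\in\CY_\ell$ for which $\beta_1$ or $\beta_2$ is scalar is $O(1/\ell)$. For any other $y$ and any index $i$, the function $g\mapsto J(g\cdot y)$ takes each value on a proportion $O(1/\ell)$ of $\SL(V_i)$. In particular $J$ takes each value on a proportion $O(1/\ell)$ of $\CY_\ell$.
\end{lemma}

\begin{proof}
No $\theta_i$ is scalar, and $\psi_by_e\psi_a^{-1}$ is scalar for at most two values of $y_e$. This gives the first assertion.

For the second, the function is a polynomial of degree at most two in the entries of $g$. So it suffices to show that it is non-constant on the algebraic group $\SL_2$. Up to replacing $g$ by $g^{-1}$, it has one of three forms.

The first is $\tr(Ag)$ with $A\ne0$, a nonzero linear form. The second is $\tr(g^{-1}AgB)$ with $A,B$ non-scalar. It is non-constant because the adjoint representation is irreducible and the trace form on it is non-degenerate. The third occurs in case (II) with $i=1$, and is $\tr(AgBg)$ with $A,B$ invertible. By the Cayley--Hamilton theorem for $Bg$, it differs by a constant from $\tr(Ag)\tr(Bg)$. A nonzero product of two linear forms is not a multiple of $\det g$, so this is non-constant too.
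\end{proof}

A \textbf{system of lines} for $y\in\CY_\ell$ is a family of lines $L_i\subset V_i$ such that
\begin{itemize}
\item $y_eL_a=L_b$ for $e=(a,b)\in\CP$;
\item $\psi_iL_i=L_1$ for non-special $i$;
\item $\theta_iL_i\subset L_i$ for special $i$.
\end{itemize}
It is determined by $L_1$, which is an eigenline of both $\beta_1$ and $\beta_2$. Any lines satisfying the last two conditions form a system for some $y$. If there is a singular index, one of the $\beta_j$ is nilpotent, so $J(y)=0$ for such a $y$. With Lemma \ref{spread} we conclude:
\begin{equation}\label{bothvalues}
\text{if $n_\infty>0$, then $J$ takes both zero and nonzero values on $\CY_\ell$.}
\end{equation}

\subsection{Relations between two conjugates}

Let $\sigma\in G_\Q$. As before a prime denotes conjugation by $\sigma$. Thus $\CU'=\sigma\CU$, the point $x'_\ell(v)$ is attached to $P'_\ell=\sigma P_\ell$, and $J'(\sigma x)=J(x)$.

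\begin{prop}\label{pairs}
Assume that $(s,s')$ is not exceptional. Let $U\subset\CU\cap\CU'$. Assume that for every admissible prime $\ell$ there is a nonzero $(a,a')\in\F_\ell^2$ such that
\begin{equation}\label{relation}
a\,J(x_\ell(v))=a'\,J'(x'_\ell(v))
\end{equation}
at all $v\in U$ where both sides are defined. Then the joint weight of $U$ is negligible.
\end{prop}

\begin{proof}
Fix $A$. We show that the joint weight is $O(H/Q^A)$.

\medskip
\textbf{Step 1: descent to a curve.} Take an admissible prime $\ell$ larger than a suitable constant times $Q^{2A}$. By Lemma \ref{spread}, a proportion $O(1/\ell)$ of $\CY_\ell\times\CY'_\ell$ satisfies the relation. Apply Proposition \ref{twovar} to $X_\ell$ and $X'_\ell$ with $R=\lceil Q^A\rceil$. In the first alternative we are done. So we may assume that $(t(s),t'(s'))$ lies on an irreducible plane curve of controlled degree and height.

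This plane curve is neither horizontal nor vertical, because $t(s)$ and $t'(s')$ have height $H$. It is defined over $kk'$. Otherwise the point would also lie on a different conjugate curve, and a resultant would show that $H$ is controlled.

Let $\Gamma$ be a component, through $(s,s')$, of its preimage in $S\times S'$. The number of components is bounded, so $\Gamma$ is defined over a field of controlled degree. It dominates both factors. The function $t'$ is controlled with respect to $t$ on the normalization $Z$ of $\Gamma$, and so $Z$ is a controlled curve.

\medskip
\textbf{Step 2: monodromy on the curve.} On $Z$ the $E_i$ are pairwise non-isogenous, and so are the $E'_i$. As $\Gamma$ is not exceptional, some $E_i$ is isogenous to no $E'_j$, and some $E'_{i'}$ is isogenous to no $E_j$.

Now take a new admissible prime $\ell\ge Q^A$, beyond the bounds of Lemma \ref{monodromy} for $Z$. The geometric monodromy group $G$ of $Z$ at level $\ell$ then contains $\SL(V_i)$ and $\SL(V'_{i'})$. It also surjects onto $\prod_j\SL(V_j)$ and onto $\prod_j\SL(V'_j)$.

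Let $(a,a')$ belong to this prime. By symmetry assume $a\ne0$. Any $G$-orbit in $\CY_\ell\times\CY'_\ell$ maps onto $\CY_\ell$ with fibers of equal size. It is a union of $\SL(V_i)$-orbits, on each of which $J'$ is constant. By Lemma \ref{spread}, the relation $aJ=a'J'$ holds on a proportion $O(1/\ell)$ of the $G$-orbit.

\medskip
\textbf{Step 3: conclusion.} Let $Y$ be the normalization of a component, through $(P_\ell,P'_\ell)$, of the preimage of $\Gamma$ in $X_\ell\times X'_\ell$. It is a controlled curve with respect to $t$, and it has a large point $P^*$ above $(P_\ell,P'_\ell)$. Let $\Sigma$ be the set of points of $Y$ above $(c,c')$ whose images satisfy the relation.

Let $z_0\in Z$ lie above $(c,c')$. Embed $\CK$ and $\CK'$ in an algebraic closure of the completion of $\Qb(Z)$ at $z_0$. The geometric generic fiber of $Y\to Z$ becomes an orbit of the monodromy group in $\CY_\ell\times\CY'_\ell$. The points of $Y$ above $z_0$ are the inertia orbits in this fiber. Step 2 applies for each $z_0$, so $\mu(\Sigma)=O(1/\ell)$.

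Apply Lemma \ref{functorial} to the two projections of $Y$. It shows that $x_{P^*}(v)\in\Sigma$ for all $v\in U$ outside a set of controlled joint weight. By Proposition \ref{equi} on $Y$, the joint weight of $U$ is at most $O(H/\ell)$ plus a negligible quantity.
\end{proof}

\subsection{Finite places}

\begin{lemma}\label{reduction}
Let $m$ be an admissible level. The following hold for almost all $v\in\CU$ not above $\CB$.
\begin{enumerate}
\item The points $s$ and $c$ have the same reduction.
\item If $n_\infty=0$ and $v\nmid m$, then $x_m(v)$ is the tuple of maps induced on $m$-torsion by the reductions $\bar\phi_e:\bar E_a\to\bar E_b$.
\item If $n_\infty>0$, then $J(x_m(v))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from (B1) and Lemma \ref{local}.

Let $\tilde X\to X_m$ be the controlled curve obtained by adjoining the $m$-torsion points of all the $E_i$. Lift $P_m$ to $\tilde P$, and let $\tilde x$ be the point attached to $\tilde P$ at $v$. By Lemma \ref{functorial} we may assume that $\tilde x$ lies above $x_m(v)$. The universal map $y_e$ takes torsion sections over $\tilde X$ to torsion sections, and at $\tilde P$ it is induced by $\phi_e$.

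Suppose that $n_\infty=0$. Let $u$ be a coordinate of a nonzero torsion section $T$. The value $u(\tilde x)$ has controlled height. So Lemma \ref{local}, applied to $u-u(\tilde x)$, shows that $T(\tilde P)$ and $T(\tilde x)$ have the same reduction for almost all $v$. This proves part 2.

Suppose that $n_\infty>0$. Isogenous curves have the same type of reduction. So, by (B1), if a pair in $\CP$ has one smooth and one singular index, no $v$ satisfies part 1. There remains case (I) with two singular indices.

Fix $\ell\mid m$. Of the $\ell$-torsion sections of $E_i$, the $\ell^2-\ell$ that are not fixed by inertia at $\tilde x$ pass through the node $X=Y=0$ there. By Lemma \ref{local}, for almost all $v$ their values at $\tilde P$ reduce to the node modulo $v$. The $\ell$ points of the subgroup $\mu_\ell$, in the $v$-adic Tate uniformization of $E_{i,s}$, do not reduce to the node. So the line fixed by inertia specializes at $\tilde P$ to $\mu_\ell$. An isogeny of Tate curves maps $\mu_\ell$ into $\mu_\ell$. Hence any $y$ representing $x_m(v)$ maps $\ker\theta_1$ to $\ker\theta_2$ modulo $\ell$. Then $\beta_1,\beta_2$ are nilpotent with the same kernel, and $J\equiv0\pmod\ell$.
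\end{proof}

For $v$ above a prime $p$, a \emph{Frobenius element} at $v$ is any $\sigma\in G_\Q$ that fixes $v$ and induces the $p$-th power map on its residue field.

\begin{prop}\label{frobenius}
Assume that $n_\infty=0$, and let $m=\ell_+\ell_-$ be a product of two distinct admissible primes. There is a point $x^*\in X_m$ above $c$ with the following property. For almost all $v\nmid m$ not above $\CB$ with $x_m(v)=x^*$, and every Frobenius element $\sigma$ at $v$, the point $(s,\sigma s)$ is not exceptional.
\end{prop}

\begin{proof}
For linked indices $a,b$, let $\phi_{ab}$ and $y_{ab}$ be the maps obtained by composing the $\phi_e^{\pm1}$, respectively the $y_e^{\pm1}$, along the path from $a$ to $b$. For non-special $a,b$ put $\psi_{ab}=\psi_b^{-1}\psi_a$.

\medskip
\textbf{Step 1: the point $x^*$.} For each $\ell\in\{\ell_+,\ell_-\}$ we choose $y\in\CY_\ell$ together with a system of lines.

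For each CM index choose an eigenline $L_i$ of $\theta_i$, with eigenvalue $\vartheta_i$. Suppose that there are two CM indices $a<b$, and that $\deg\theta_a/\deg\theta_b=q_0^2$ with $q_0\in\Q_{>0}$. In that case we arrange that
\begin{equation}\label{signs}
\vartheta_a\equiv q_0\vartheta_b\pmod{\ell_+},\qquad\vartheta_a\equiv-q_0\vartheta_b\pmod{\ell_-}.
\end{equation}
For the non-special indices choose any lines matched by the $\psi_i$. Then choose the $y_e$ with $y_eL_a=L_b$.

Let $(a,b)$ be an ordered pair of distinct, linked, non-special indices. Let $r_{ab}\in\F_\ell^\times$ be the ratio of the eigenvalues of $\psi_{ab}^{-1}y_{ab}$ on $L_a$ and on $V_a/L_a$. Then $r_{ba}=r_{ab}^{-1}$, and $r_{23}=r_{13}/r_{12}$ in case (II). For pairs in $\CP$ these ratios range independently over cosets of the squares as the $y_e$ vary. Since $\ell$ is large, we can make all the $r_{ab}$ distinct. In particular none of them equals $1$.

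Now $\beta_1$ and $\beta_2$ each have two distinct eigenvalues, and they share the eigenline $L_1$. Composing the last $y_e$ with a unipotent map preserving $L_b$ moves the second eigenline of $\beta_2$. It changes neither $\beta_1$ nor the ratios. So we can arrange that $L_1$ is the only common eigenline. Then $\beta_1$ and $\beta_2$ do not commute, and $(L_i)$ is the only system of lines for $y$.

Let $x^*$ be the point defined by these two choices of $y$.

\medskip
\textbf{Step 2: a symmetry of the reduction.} Let $v\nmid m$, above $p\notin\CB$, satisfy $x_m(v)=x^*$ and the conclusions of Lemma \ref{reduction}. Suppose that $(s,s')=(s,\sigma s)$ lies on an exceptional curve $\Gamma$, with permutation $\pi$. Since $\sigma$ fixes $v$, the point $s'$ has the same reduction as $c'$. Choose $z\in\hat\Gamma$ above $(s,s')$, and $z_0$ as in (B2). Let $\bar\Psi_i$ be the common reduction of $\Psi_{i,z}$ and $\Psi_{i,z_0}$.

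The reduction of $E'_{i,c'}$ is $\bar E_i^{(p)}$. Composing $\bar\Psi_i$ with the Frobenius isogeny $\bar E_i\to\bar E_i^{(p)}$, we obtain
\[
F_i:\bar E_i\longrightarrow\bar E_{\pi(i)},\qquad\deg F_i=p\deg\Psi_i .
\]

If $a,b$ are linked, then $\Psi_{b,z}\,\phi'_{ab}\,\Psi_{a,z}^{-1}$ is a quasi-isogeny $E_{\pi(a),s}\to E_{\pi(b),s}$. So $\pi(a)$ and $\pi(b)$ are linked. As these curves have no CM, the quasi-isogeny is a rational multiple of $\phi_{\pi(a)\pi(b)}$.

The same argument at $z_0$ shows that $\pi$ preserves the set of CM indices, and that the $\Psi_{i,z_0}$ carry $\psi'_{ab}$ and $\theta'_a$ to rational multiples of $\psi_{\pi(a)\pi(b)}$ and $\theta_{\pi(a)}$. For the last assertion, note that the elements of trace zero in a quadratic field form a line.

The Frobenius isogenies intertwine the reduction of any homomorphism with the reduction of its conjugate by $\sigma$. Therefore
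\begin{equation}\label{symmetry}
F_b\bar\phi_{ab}F_a^{-1}\in\Q^\times\bar\phi_{\pi(a)\pi(b)},\quad
F_b\bar\psi_{ab}F_a^{-1}\in\Q^\times\bar\psi_{\pi(a)\pi(b)},\quad
F_a\bar\theta_aF_a^{-1}\in\Q^\times\bar\theta_{\pi(a)} .
\end{equation}
All degrees here are prime to $m$, so the rational factors are units at $\ell_\pm$. Reduction identifies $V_i$ with $\bar E_i[m]$, and $\bar\phi_e$ then acts as $y_e$. By \eqref{symmetry}, the lines $F_iL_i\subset V_{\pi(i)}$ form a system of lines for $y$. By uniqueness,
\[
F_iL_i=L_{\pi(i)}\qquad\text{modulo both $\ell_+$ and $\ell_-$.}
\]

\medskip
\textbf{Step 3: the permutation is trivial.} There are at most two CM indices. Suppose that $\pi$ exchanges two of them, $a<b$. Then $F_a\bar\theta_aF_a^{-1}=q\bar\theta_b$ with $q\in\Q$ and $q^2=\deg\theta_a/\deg\theta_b$. This gives $\vartheta_a\equiv q\vartheta_b$ modulo both primes, contrary to \eqref{signs}. So $\pi$ fixes each CM index. In case (III) it then also fixes the index linked to it.

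Every other index belongs to a pair $(a,b)$ of distinct, linked, non-special indices. By \eqref{symmetry} we have $r_{\pi(a)\pi(b)}=r_{ab}$. The ratios are distinct, so $\pi$ fixes $a$ and $b$. Hence $\pi=1$.

\medskip
\textbf{Step 4: contradiction.} Define $\bar\beta_1,\bar\beta_2\in\End(\bar E_1)\otimes\Q$ by the formulas of Section \ref{sec:trace}, with $\bar\phi_e$ in place of $y_e$. By \eqref{symmetry} and a comparison of degrees, $F_1\bar\beta_jF_1^{-1}=\pm\bar\beta_j$. Both $F_1$ and $\bar\beta_j$ act invertibly on the line $L_1$, so the sign is $+$.

The elements $\bar\beta_1,\bar\beta_2$ do not commute. So $\End(\bar E_1)\otimes\Q$ is a quaternion algebra, and they generate it. It follows that $F_1\in\Q$, so that $\deg F_1$ is a square. But $p$ divides $\deg F_1$ exactly once.
\end{proof}

\section{Height bounds and Zilber--Pink}\label{sec:heights}

\subsection{The height bound}\label{sec:proofheight}

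\begin{proof}[Proof of Theorem \ref{heightbound}]
We show that the sequence of Section \ref{sec:reductions} cannot exist.

\medskip
\textbf{Case 1: all indices are smooth.} First, the part of $\CU$ above any one place of $k$ has negligible weight. Indeed, if it is non-empty it is a single $G_k$-orbit. By \eqref{equivariance} and \eqref{galoisJ}, $J(x_\ell(v))$ is constant on it wherever it is defined. By Lemma \ref{spread} and Proposition \ref{equi}, its weight is $O(H/\ell)$ plus a negligible quantity. We may take $\ell\ge Q^A$ for any $A$.

Let $m$ and $x^*$ be as in Proposition \ref{frobenius}, and let $D$ be the degree of $t$ on $X_m$. By Proposition \ref{equi}, the places with $x_m(v)=x^*$ have weight $H/D$ up to a negligible quantity. The field $k$ has $O(d)$ places above $\CB\cup\{\ell_+,\ell_-\}$. Remove these, and a further set of controlled weight. We are left with a set $U^*\subset\CU$ of weight at least $H/(2D)$, at every place of which the conclusion of Proposition \ref{frobenius} holds.

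For each of the $d$ embeddings $\iota:k\to\Qb$, let $U_\iota$ be the set of $v\in U^*$ having a Frobenius element that restricts to $\iota$. For some $\iota$ the weight of $U_\iota$ is at least $H/(2Dd)$. Let a prime denote conjugation by $\iota$. Since $U_\iota$ is non-empty, $(s,s')$ is not exceptional.

Let $v\in U_\iota$, with Frobenius element $\sigma$ extending $\iota$. As $\sigma v=v$, we have
\[
v\in\CU',\qquad\delta_{s'}(v)=\delta_s(v),\qquad x'_\ell(v)=\sigma x_\ell(v).
\]
By \eqref{galoisJ} the function $J'$ depends only on $\iota$. Hence $J'(x'_\ell(v))=J(x_\ell(v))$ for every admissible $\ell$. By Proposition \ref{pairs} the joint weight of $U_\iota$ is negligible. But it equals the weight of $U_\iota$, and $Dd$ is controlled. This is a contradiction.

\medskip
\textbf{Case 2: some index is singular.} By Lemma \ref{finiteexc}, and since $[k:K(s)]\le4$, there is a constant $n_0$ such that $(s,\iota s)$ is exceptional for at most $n_0$ of the $K$-embeddings $\iota:k\to\Qb$. Fix an integer $b$ with
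\[
2^b-1>n_0\,[K:\Q]\,|\CB| ,
\]
and let $m=\ell_1\cdots\ell_b$ be an admissible level. Let $D$ be the degree of $t$ on $X_m$.

For a non-empty subset $I\subset\{1,\dots,b\}$, let $\Sigma_I$ be the set of points of $X_m$ above $c$ at which
\[
J\not\equiv0\pmod{\ell_j}\iff j\in I .
\]
These sets are disjoint. They are non-empty by \eqref{bothvalues}, and stable under $G_K$ by \eqref{galoisJ}.

The set $\{v\in\CU:x_m(v)\in\Sigma_I\}$ is therefore stable under $G_k$. By Proposition \ref{equi} and part 3 of Lemma \ref{reduction}, its part above $\CB$ has weight at least $H/(2D)$. The places above $\CB$ have total mass $|\CB|$. So this part contains all the places above some place $w_I$ of $k$ at which
\[
\delta_s\ge H_0:=\frac{H}{2D|\CB|}.
\]
The $2^b-1$ places $w_I$ are distinct. By the choice of $b$, more than $n_0$ of them lie above a single place of $K$.

Fix $v\in\CM$ above one of these. For each $w_I$ among them, choose $\sigma_I\in G_K$ such that $\sigma_I^{-1}v$ lies above $w_I$. The restrictions of the $\sigma_I$ to $k$ are distinct, because they induce distinct places of $k$ from $v$. So for one of them, say $\sigma$, the point $(s,s')=(s,\sigma s)$ is not exceptional.

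Let $U$ be the orbit of $v$ under $G_{kk'}$. It lies in $\CU\cap\CU'$ and has mass at least $1/d^2$. Both $\delta_s$ and $\delta_{s'}$ are at least $H_0$ on it. So its joint weight is at least $H_0/d^2$, which is not negligible.

On the other hand, let $\ell$ be admissible. By \eqref{equivariance} and \eqref{galoisJ}, replacing $v$ by $\rho v$ with $\rho\in G_{kk'}$ multiplies $J(x_\ell(v))$ and $J'(x'_\ell(v))$ by the same factor $\chi(\rho)^{-n_\infty}$. So a single relation \eqref{relation} holds on all of $U$. This contradicts Proposition \ref{pairs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onerelation}]
Neither coordinate is constant on $C$, since a constant coordinate would be special. The height bound is case (I) of Theorem \ref{heightbound}. At a non-CM point, $N$ is the least degree of an isogeny between the two elliptic curves. So the second inequality follows from the first and Theorem \ref{isogthm}.
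\end{proof}

\subsection{Cases of the Zilber--Pink conjecture}

Let $C\subset Y(1)^n$ be a Hodge generic curve. For distinct two-element subsets $e=\{a,b\}$ and $e'=\{a',b'\}$ of $\{1,\dots,n\}$, put
\[
C(e,e')=\{s\in C(\C):\ s_a\sim s_b\text{ and }s_{a'}\sim s_{b'}\}.
\]
These points are algebraic. The next lemma is the counting argument of \cite[\S5]{HP12}, as used in \cite{DO25,Pap24}. We recall its proof.

\begin{lemma}\label{counting}
If $h(s)\le\kappa_1[\Q(s):\Q]^{\kappa_2}$ for all $s\in C(e,e')$ whose coordinates indexed by $e\cup e'$ are non-special, then $C(e,e')$ is finite.
\end{lemma}

\begin{proof}
If one of these coordinates is special, so is the other one in its pair. By Andr\'e's theorem \cite{And98}, a non-special plane curve has finitely many CM points, so this happens for finitely many $s$. For the other points, let $M,N$ be the degrees of the cyclic isogenies, and $T=\max\{M,N\}$. By Theorem \ref{isogthm} we have $[\Q(s):\Q]\gg T^\eta$ for some $\eta>0$. It suffices to bound $T$.

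Let $\mathcal F\subset\HH$ be the standard fundamental domain. The set of triples $(g,g',\tau)$ with $g,g'\in\mathrm{GL}_2^+(\R)$, $\tau\in\mathcal F^n$ and
\[
j(\tau)\in C,\qquad g\tau_a=\tau_b,\qquad g'\tau_{a'}=\tau_{b'}
\]
is definable in $\R_{\mathrm{an},\exp}$. The conjugates of $s$ over a field of definition of $C$ give $\gg T^\eta$ such triples with distinct $\tau$, in which $g,g'$ have integer entries of size $T^{O(1)}$ \cite[Lemma 5.2]{HP12}. If $T$ is large, \cite[Corollary 7.2]{HP16} yields a real analytic path in this set along which $(g,g')$ is semi-algebraic and $\tau$ is not constant.

Let $r$ be the number of non-constant coordinates of $C$. Two constant coordinates are not isogenous, so they are not connected by the pairs $e,e'$. Hence, along the path, two of the non-constant $\tau_i$ are rational functions of the others and of the entries of $g,g'$. Those entries generate a field of transcendence degree at most one over $\C$. So the $r$ non-constant $\tau_i$ are algebraically dependent along the path, and therefore on an analytic component of the preimage of $C$. This contradicts Theorem \ref{dense}.
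\end{proof}

\begin{theorem}\label{zpgen}
Let $C\subset Y(1)^n$ be a Hodge generic curve. The set $C(e,e')$ is finite in each of the following cases.
\begin{enumerate}
\item The pairs $e$ and $e'$ have an index in common.
\item At some point of $\bar C(\Qb)$, both coordinates indexed by $e$, or both coordinates indexed by $e'$, are special.
\item At some point of $\bar C(\Qb)$, the non-special coordinates indexed by $e\cup e'$ are pairwise isogenous.
\end{enumerate}
\end{theorem}

Case 1 is due to Papas \cite{Pap26}.

\begin{proof}
We check the hypothesis of Lemma \ref{counting}. We may assume that there is a point $s$ as in that lemma. The height of a point of $C$ is at most a constant multiple of one plus the height of any non-constant coordinate. So it is enough to prove the bound on a projection of $C$ that is a curve.

Suppose that a coordinate in one of the pairs is constant, say $x_a$. Then $x_b$ is not constant, as $C$ is Hodge generic. By Theorem \ref{isogthm}, the curve with invariant $s_b$ is isogenous to a fixed curve by an isogeny of degree $M\ll[\Q(s):\Q]^{O(1)}$. Faltings heights differ by at most $\frac12\log M$ under such an isogeny. So $h(s)\ll1+\log[\Q(s):\Q]$.

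Now assume that all coordinates indexed by $e\cup e'$ are non-constant. In case 1, apply case (II) of Theorem \ref{heightbound}, taking for $c$ any one of the points under consideration. In case 2, apply case (I).

In case 3 we may assume that neither of the first two cases holds. The pairs are then disjoint, and each contains a coordinate that is non-special at the given point. After renumbering we are in case (III). It gives the bound except at the points where all four coordinates are isogenous. Those are finite in number by case 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zpmain}]
A special subvariety of codimension at least two lies in one of codimension two. The latter either has a constant coordinate or is a component of the locus defined by two modular relations on distinct pairs of coordinates. By \cite[Theorem 2]{HP12}, a Hodge generic curve over $\Qb$ has only finitely many points on subvarieties of the first kind. Its points on subvarieties of the second kind lie in the sets $C(e,e')$. These are finite by case 3 of Theorem \ref{zpgen}.
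\end{proof}

\begin{remark}\label{limit}
The full conjecture for curves would follow if the point $c$ could be any point of $C(e,e')$. This means allowing $c_1\sim c_2$ and $c_3\sim c_4$ in two different non-CM isogeny classes. The analogues of $\beta_1$ and $\beta_2$ then act on different elliptic curves. Each can commute with the Frobenius endomorphism of its own curve, whatever the point above $c$, so Step 4 of Proposition \ref{frobenius} gives no contradiction. We have no substitute for that step. What Theorem \ref{zpmain} shows is that the closure of a counterexample cannot meet any special curve.
\end{remark}

\end{document}
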